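\documentclass[prb]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{An equilibrium superglass in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A superglass is a superfluid whose density is frozen in an amorphous
profile. In finite dimension and without quenched disorder, its existence
has rested on simulations of quenched samples or on the hypothesis of an
ideal glass transition. We construct a translation invariant lattice model
of identical bosons in three dimensions, with short-range hopping and
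repulsive two-body interactions, and prove that its equilibrium state is a
superglass from zero temperature up to a temperature proportional to the
density. The Gibbs state splits into uncountably many states with amorphous
density profiles. Each is almost completely Bose condensed in an amorphous
orbital. The superfluid stiffness is strictly positive, and density
fluctuations do not relax in real time. No glass transition is assumed and
no mean-field or replica approximation is made.
\end{abstract}

\maketitle

\section{Introduction}

A glass remembers where its particles are. A superfluid exchanges them
across the whole sample. That one system can do both was suggested by
simulations of rapidly quenched helium~\cite{BPS}, and the resulting state
was named a superglass.

Biroli, Chamon and Zamponi~\cite{BCZ} gave an analytic theory of this phase.
They studied bosons in three dimensions whose ground state is the square
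root of the Boltzmann measure of classical hard spheres, and translated the
properties of the hard sphere glass to the quantum problem. The limits of
this approach are stated in their paper. The ideal glass transition is a
working hypothesis, and for identical particles the glass is metastable. The
mapping requires tuned three-body forces and holds only at zero temperature.
The condensate fraction is minute. Finally, the critical velocity vanishes,
and superfluidity is argued for by adding a perturbation treated at first
order.

Later work found equilibrium superglasses on random
graphs~\cite{Carleo,Foini}, in fully connected models~\cite{Yu,Piekarska},
and in Monte Carlo simulations with random interactions~\cite{Tam}. Without
disorder, a superglass was seen on the triangular lattice as an
out-of-equilibrium state reached by a simulated quench~\cite{Angelone}. On
the rigorous side, non-periodic Gibbs states are known in classical spin
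models~\cite{Slawny,vEM,MT}, and order based on parity checks has been shown
to survive weak quantum perturbations~\cite{Yin}. Bose condensation in the
thermodynamic limit is known for half-filled hard-core bosons~\cite{KLS}
and, very recently, for the dilute hard sphere gas~\cite{OAI}. To our
knowledge, no finite-dimensional system without disorder has been proved to
be both an amorphous solid and a superfluid in thermal equilibrium. The
purpose of this work is to exhibit one.

Our strategy is to let the bosons gather in droplets, one in each cell of a
cubic lattice. A droplet can sit on any of eight sites of its cell. The
repulsion between neighboring cells imposes parity checks on these
positions, and almost all solutions of the checks are amorphous. The
Hamiltonian has no sign problem in two different bases. One basis shows that
violated checks are rare, with no expansion in the hopping. The other lets
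us transport particles through the frozen structure.

Two ingredients are borrowed. The algebraic treatment of defects goes back
to Holszty\'nski and Slawny~\cite{HS}, and our checks belong to the family
studied in Refs.~\onlinecite{Ledrappier,Schmidt,NM}. Our proof of
condensation is a lattice adaptation of the method of
Ref.~\onlinecite{OAI}: trajectories are modified during a short time along a
random route that avoids defects, and the cost is controlled by the
encounters of two routes. That method builds on
Refs.~\onlinecite{BPP,HM,Abbe,GS}. We derive what we need from both. The
drawback of our approach is that the model lives on a lattice and its
interaction is designed for the purpose. It does not settle whether hard
spheres or helium have an ideal glass phase.

\section{Summary of the main results}
\label{sec:summary}

In Section~\ref{sec:model} we introduce the Hamiltonian,
Eq.~(\ref{H}). The cells $v$ form a periodic cubic lattice of side $L$, and
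each contains eight sites $s\in\Ft^3$. We write $a_{vs}$ for the boson
operators, and
\[
n_{vs}=a^\dagger_{vs}a_{vs},\qquad N_v=\sum_s n_{vs},\qquad
A_v=\sum_s a_{vs}.
\]
The parameters are the repulsion $U$ inside a cell, the repulsion $V$
between cells, the nominal filling $\nu$ and the temperature $T=1/\beta$.
The hopping amplitude, $\hbar$ and $k_B$ equal one. Averages are grand
canonical, and $T=0$ means the limit $\beta\to\infty$ at fixed $L$. The
thermodynamic limit is taken along $L=2^m-1$ with all parameters fixed.
Distances are measured in the maximum norm.

We shall prove the following statement. {\it Fix $V>0$ and
$0<\epsilon_0<1$. For every sufficiently large $U$ there are positive
constants $\nu_0,\theta,c$ such that, for all $\nu\ge\nu_0$ and
$0\le T\le\theta\nu$, the model has the four properties below.}

\begin{enumerate}
\item {\it Off-diagonal long range order} (Section~\ref{sec:odlro}). For
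large $L$ and all $v,w$,
\begin{equation}\label{R1}
|\la N_v\ra-\nu|\le\epsilon_0\nu,\qquad
\la A_v^\dagger A_w\ra\ge(1-\epsilon_0)\nu .
\end{equation}

\item {\it Amorphous states} (Sections~\ref{sec:dec} and \ref{sec:ea}).
Every infinite volume limit $\omega$ of the Gibbs state decomposes as
$\omega=\int d\alpha\,\omega_\alpha$. Here $\alpha=(\alpha_v)$ runs over an
uncountable group of patterns of droplet positions, and $d\alpha$ is its
uniform measure. The pattern can be read from the occupations outside any
finite region, and almost every pattern has no period. The profiles
$\rho_\alpha(v,s)=\omega_\alpha(n_{vs})$, whose mean we call $\rho$, satisfy
\begin{equation}\label{R2}
q_{\rm EA}\equiv\int d\alpha\Big(\frac{\rho_\alpha(v,s)}{\rho}-1\Big)^2
\ge7-\epsilon_0,\qquad
\int d\alpha\,\frac{\rho_\alpha(v,s)\rho_\alpha(w,s')}{\rho^2}=1
\quad\text{if }|v-w|>2 .
\end{equation}
Each state is condensed in the orbital that follows its own pattern:
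\begin{equation}\label{R2b}
\omega_\alpha(a^\dagger_{v\alpha_v}a_{w\alpha_w})\ge(1-\epsilon_0)\nu
\qquad\text{for all }v,w.
\end{equation}

\item {\it Dynamical arrest} (Section~\ref{sec:dyn}). With
$\delta n=n_{vs}-\la n_{vs}\ra$, for every real time $t$,
\begin{equation}\label{R3}
\liminf_{L\to\infty}
\frac{{\rm Re}\,\la\delta n(t)\,\delta n\ra}{\la n_{vs}\ra^2}
\ge7-\epsilon_0 .
\end{equation}

\item {\it Superfluidity} (Section~\ref{sec:sf}). For large $L$ the helicity
modulus along each axis satisfies
\begin{equation}\label{R4}
\Upsilon\ge c\,\nu .
\end{equation}
\end{enumerate}
The value $7$ is the one reached when each cell holds $\nu$ particles frozen
on a single site. The limits of the result are discussed in
Section~\ref{sec:concl}, and a geometric estimate is deferred to the
Appendix.

\section{From parity checks to interacting bosons}
\label{sec:model}

\subsection{The Hamiltonian}

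Write $s=(s_0,s_1,s_2)$, with addition modulo two. For a particle at $(v,s)$
and one at $(v+e_j,s')$ consider the equations
\begin{equation}\label{checks}
j=1:\quad s_0'=s_1,\ \ s_1'=s_2;\qquad
j=2:\quad s_0'=s_0+s_1;\qquad
j=3:\quad s_0'=s_0+s_1+s_2 .
\end{equation}
Each equation, on each bond of the corresponding direction, is a {\it check}
$k$. Every cell takes part in eight checks. Let $D_k$ be the number of pairs
of particles that violate $k$. The Hamiltonian is
\begin{equation}\label{H}
H=-\sum_{\la vw\ra}K_{vw}+\frac U\nu\sum_vh_v+\frac V\nu\sum_kD_k,
\end{equation}
where
\[
K_{vw}=A_v^\dagger A_w+A_w^\dagger A_v,\qquad
h_v=(N_v-\nu)^2+\sum_{s\ne s'}n_{vs}n_{vs'} .
\]
This is an extended Bose-Hubbard model with repulsive pair interactions and
chemical potential $2U$. A particle can hop along any {\it link}, that is,
any pair of sites in adjacent cells. The hopping connects all configurations
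with the same total number of particles.

The proof uses a small number $\eta\le1/10$ and a large number $M$. Given
$V$ and $\epsilon_0$, we choose in this order $\eta$, $U$, $M$, $\nu$, and
finally $L$. The letter $C$ denotes absolute constants. We assume
\begin{equation}\label{Trange}
T\le\theta\nu,\qquad\theta=\min(1/U,1/M).
\end{equation}
All bounds are uniform in $T>0$ in this range, so they also hold at $T=0$.

\subsection{Patterns and symmetries}
\label{sec:patterns}

A {\it pattern} is a choice of one position $\alpha_v$ per cell that
satisfies every check. The patterns on $\mathbb Z^3$ form a compact group
$\cC$. Since the checks are linear, every pattern on the torus defines a
symmetry $\cS_\alpha:(v,s)\mapsto(v,s+\alpha_v)$ of $H$.

The checks along $e_1$ say that $\alpha_v=(b_v,b_{v+e_1},b_{v+2e_1})$ for a
field of bits $b$. Let $x,y,z$ be the unit shifts, $(xb)_v=b_{v+e_1}$ and so
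on. The other checks read
\begin{equation}\label{fg}
fb=gb=0,\qquad f=1+x+y,\qquad g=1+x+x^2+z .
\end{equation}
A parity of finitely many bits has the form $(Pb)_0$, where $P$ is a Laurent
polynomial over $\Ft$. Set $\hat P(x)=P(x,1+x,1+x+x^2)$. If $\hat P=0$, then
$P$ is in the ideal generated by $f$ and $g$, and the parity vanishes on
$\cC$. If $\hat P\ne0$, then for all large $m$ the field with $2^m$ elements
contains an $a$ with $a(1+a)(1+a+a^2)\neq0$ and $\hat P(a)\ne0$. With ${\rm
tr}$ the trace of this field over $\Ft$,
\[
b_v={\rm tr}\,[\lambda\,a^{v_1}(1+a)^{v_2}(1+a+a^2)^{v_3}]
\]
solves Eq.~(\ref{fg}) and has period $2^m-1$ along each axis. For a suitable
$\lambda$ it gives $(Pb)_0={\rm tr}[\lambda\hat P(a)]=1$. We draw three
consequences.

(a) In a fixed finite region and for large $m$, torus patterns obey the same
linear relations as patterns in $\cC$, so they have the same restrictions.
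Every limit state is therefore invariant under all $\cS_\alpha$,
$\alpha\in\cC$.

(b) Under $d\alpha$, a nontrivial parity $P$ is uncorrelated with the
translate by $u$ of a nontrivial parity $P'$ unless
\[
\hat P=x^{u_1}(1+x)^{u_2}(1+x+x^2)^{u_3}\hat P' .
\]
The three factors are distinct irreducible polynomials, so this holds for at
most one $u$. Hence $d\alpha$ is mixing under translations. The nontrivial
parities of a single $\alpha_v$ correspond to the nonzero polynomials in $x$
of degree at most two. Thus $\alpha_v$ is uniform, and $\alpha_v,\alpha_w$
are independent if $|v-w|>2$. By the ergodic theorem the spatial averages of
almost every pattern equal the averages over $d\alpha$. In particular, almost
every pattern has no period.

(c) In characteristic two, $f^\ell=1+x^\ell+y^\ell$ when $\ell$ is a power
of two. Every pattern therefore obeys
\begin{equation}\label{frob}
\alpha_v=\alpha_{v+\ell e_1}+\alpha_{v+\ell e_2},\qquad\ell=1,2,4,\dots
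\end{equation}

\subsection{Formation of droplets}

Let $\sigma_v$ be the most occupied site of cell $v$, with ties broken
arbitrarily, and let $\delta_s$ be the unit vector on site $s$. Since
$(N_v-n_{v\sigma_v})^2\le N_v^2-\sum_sn_{vs}^2\le h_v$, the vector of
occupations $n_v$ obeys
\begin{equation}\label{l1}
\|n_v-\nu\delta_{\sigma_v}\|_1\le|N_v-\nu|+2(N_v-n_{v\sigma_v})
\le3\sqrt{h_v}.
\end{equation}
We say that $v$ {\it has a droplet} if the left side is at most $\eta\nu$.

We need a bound on $h_v$ for a family of Hamiltonians $H'$. They are
obtained from $H$ by replacing $U$ with cell-dependent values in $[U/2,U]$
and multiplying each $K_{vw}$ by a factor in $[1,e^2]$. Let
$X=\max_v\la N_v\ra'$, which is finite in finite volume. From
$K_{vw}\le8(N_v+N_w)$ we get $\la K_{vw}\ra'\le16X$.

Construct a trial state by tracing out cell $v$ and putting in its place a
diagonal state, in which $n_{v0}-\lceil\nu\rceil$ and the seven other
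occupations are independent and uniform in $\{0,\dots,\Delta-1\}$. Here
$\Delta=\lceil\nu/U\rceil$ and $\nu\ge U\ge2$. In this state
$h_v\le C\nu^2/U$ and the hopping terms at $v$ have zero mean. Since
$D_k\ge0$, the energy changes by at most
\[
-\frac U{2\nu}\la h_v\ra'+C(1+V)(\nu+X).
\]
A mode with mean occupation at most $X$ has entropy at most $\ln[e(1+X)]$.
By subadditivity, the entropy decreases by at most
$8\ln[e(1+X)/\Delta]\le8(1+X)/\Delta$. As $T\le\Delta$, the Gibbs
variational principle gives
\[
\la h_v\ra'\le C(1+V)\,\nu(\nu+X)/U .
\]
At a cell where $X$ is attained, $\la h_v\ra'\ge(X-\nu)^2$. For large $U$
this forces $X\le2\nu$. Therefore
\begin{equation}\label{apriori}
\la h_v\ra'\le C(1+V)\nu^2/U\le\eta^2\nu^2,\qquad
\la K_{vw}\ra'\le32\nu ,
\end{equation}
where we again took $U$ large. This proves the first part of
Eq.~(\ref{R1}).

\subsection{Imaginary time trajectories and rarity of defects}
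\label{sec:defects}

Expanding $Z=\Tr\,e^{-\beta H}$ in the hopping gives a probability measure
$\Pb$ on periodic trajectories $n(t')$ of the occupations in imaginary time.
The weight is the exponential of minus the integrated interaction energy,
times $\sqrt{n_i(n_{i'}+1)}$ for each hop from a site $i$ to a site $i'$. We
study the {\it window} $[0,\tau]$, with $\tau=M/\nu\le\beta$. Let $J_v$ be
the number of hops into or out of $v$ in the window.

For a set $\cA$ of cells, let $H'$ be obtained by halving $U$ on $\cA$ and
multiplying each $K_{vw}$ by $e$ once for each end in $\cA$. By the
Peierls-Bogoliubov inequality and Eq.~(\ref{apriori}), the free energies
obey $F-F'\le\la H-H'\ra'\le C_0(1+V)\nu|\cA|$, with $C_0$ absolute.
H\"older's inequality for traces then gives
\begin{equation}\label{tilt}
\Ex\exp\sum_{v\in\cA}\Big[J_v+\frac U{2\nu}\int_0^\tau h_v\,dt'\Big]
=\frac{\Tr\,e^{-(\beta-\tau)H}e^{-\tau H'}}Z
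\le e^{\tau(F-F')}\le e^{C_0(1+V)M|\cA|}.
\end{equation}
Set $W=C_0(1+V)+1$. Take $U\ge72W/\eta^2$ and $\nu\ge384WM/\eta$. Call a
cell {\it good} if it has a droplet at time $0$ and each of its $384$ links
carries at most $WM$ hops in the window. A good cell stays within $2\eta\nu$
of $\nu\delta_{\sigma_v}$ throughout the window.

By Eq.~(\ref{l1}), a cell is good if $J_v\le WM$ and
$h_v\le(\eta\nu/6)^2$ at some time in the window. For any cell that is not
good, the bracket in Eq.~(\ref{tilt}) is therefore at least $WM$. Markov's
inequality yields
\begin{equation}\label{rare1}
\Pb(\text{no cell of $\cA$ is good})\le e^{-M|\cA|}.
\end{equation}

To control the checks we use a second basis, in the spirit of the
Griffiths-Ginibre inequalities~\cite{Ginibre}. For $\chi\in\Ft^3$ define
\[
\tilde a_{v\chi}=\frac1{\sqrt8}\sum_s(-1)^{\chi\cdot s}a_{vs},\qquad
\tilde n_{v\chi}=\sum_s(-1)^{\chi\cdot s}n_{vs}
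=\sum_{\chi'}\tilde a^\dagger_{v,\chi+\chi'}\tilde a_{v\chi'} .
\]
In the occupation basis of the modes $\tilde a$, the operator $N_v$ is
diagonal, while $A_v=\sqrt8\,\tilde a_{v0}$ and $\tilde n_{v\chi}$ have
nonnegative matrix elements. A check between $v$ and $w$ has the form
$\chi\cdot s=\chi'\cdot s'$, and
\[
D_k=\tfrac12\big(N_vN_w-\tilde n_{v\chi}\tilde n_{w\chi'}\big),\qquad
h_v=(N_v-\nu)^2+N_v^2-\tfrac18\sum_\chi\tilde n_{v\chi}^2 .
\]
Thus $H$ is a diagonal operator minus a sum of matrices with nonnegative
entries. Let $H''$ be obtained by reversing the sign of
$\tilde n_{v\chi}\tilde n_{w\chi'}$ for the checks in a set $\cA$. Comparing
Dyson series term by term, in each sector of fixed particle number, shows
that the entries of $e^{-\tau H''}$ are bounded in modulus by those of
$e^{-\tau H}$. Back in the original basis,
\begin{equation}\label{dia}
\Ex\exp\Big[-\frac V\nu\sum_{k\in\cA}\int_0^\tau
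\tilde n_{v\chi}\tilde n_{w\chi'}\,dt'\Big]
=\frac{\Tr\,e^{-(\beta-\tau)H}e^{-\tau H''}}Z\le1 .
\end{equation}
If the droplet positions of two good cells violate $k$, the integrand is at
most $-(1-2\eta)^2\nu^2\le-\nu^2/2$. Hence
\begin{equation}\label{rare2}
\Pb(\text{all checks of $\cA$ join good cells and are violated})
\le e^{-VM|\cA|/2}.
\end{equation}

A cell belongs to the {\it defect set} $B$ unless it and its six neighbors
are good and their droplet positions satisfy its eight checks. Each defect
thus has one of $15$ possible causes: seven cells and eight checks. Any set
$\cA$ of cells contains at least $|\cA|/125$ cells at mutual distance at
least three. Their causes are distinct, and at least half are of the same
kind. Equations (\ref{rare1}) and (\ref{rare2}) give, for large $M$,
\begin{equation}\label{sparse}
\Pb(\cA\subset B)\le\varepsilon^{|\cA|},\qquad
\varepsilon=\big(15\,e^{-\min(1,V/2)M/2}\big)^{1/125}.
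\end{equation}
We can make $\varepsilon$ as small as we wish by increasing $M$.

Join two defects when their distance is at most three, and call the
components {\it clumps}. The {\it box} of a clump is its bounding box
enlarged by two in every direction. A cell is {\it free} if it lies in no
box. On the torus we also require that all clumps have fewer than $L/10$
cells, so that boxes are well defined. At most $C^n$ possible clumps of $n$
cells contain a given cell. Therefore, for large $L$,
\begin{equation}\label{free}
\Pb(v\text{ is not free})\le\sum_{n\ge1}(6n+5)^3(C\varepsilon)^n
+L^3(C\varepsilon)^{L/10}\le C\varepsilon .
\end{equation}

\section{The superglass phase}

\subsection{Off-diagonal long range order}
\label{sec:odlro}

We shall show that moving one particle between two distant droplets hardly
changes the distribution of the configuration at time $\tau/2$.

\subsubsection{Channels}

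A {\it channel} $e$ is the link joining the droplets of two adjacent cells
outside $B$. Its {\it record} $\xi_e$ lists the times and directions of its
hops in the window. The {\it environment} $\cE$ consists of the trajectory
outside the window, the set of channels, all hops on the other links, and
the net flux $d_e$ through each channel.

Replace the records by any others with the same net fluxes and at most $WM$
hops each. The configurations at times $0$ and $\tau$ and the set $B$ are
unchanged, and each droplet involved keeps at least $(1-2\eta)\nu$
particles. Given $\cE$, the records therefore range over a product set.

For a channel with ends $i,i'$ let $\lambda_e=\sqrt{n_i(0)n_{i'}(0)}$. Let
$\pi_e$ be the probability measure on its allowed records that gives weight
$\lambda_e\,dt'$ to each hop. The conditional law of the records is
$w(\xi)\prod_e\pi_e(d\xi_e)$, with $w\propto e^{-\Phi}$.

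The function $\Phi$ is a sum of one term per cell and one per bond. Each
term depends only on channels that end in its cell or cells. If it depends
on any channel, these cells are good, and their occupations vary by at most
$CWM$. The interaction energies therefore contribute variations of at most
$C(U+V)WM\tau$. The remaining contribution comes from replacing occupations
by their initial values in the square roots, at the droplet sites. There are
at most $CWM$ such factors per cell, each within $1\pm CWM/\nu$. Thus every
term of $\Phi$ varies over the product set by at most
\begin{equation}\label{osc}
\delta_1=C\,[(U+V)W+W^2]\,M^2/\nu .
\end{equation}

Orient a channel, and let $k_e$ be its net flux during $[0,\tau/2]$. We
claim that the law $p$ of $k_e$ under $\pi_e$ is almost invariant under a
unit shift. The numbers $j_\pm$ of hops in the two directions have weight
$(\lambda_e\tau)^j/(j_+!\,j_-!)$, where $j=j_++j_-\le WM$ and
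$j_+-j_-=d_e$. Since $\lambda_e\tau\ge M/2$, going from $j$ to $j+2$
multiplies the weight by at least $M^2/(j+2)^2$. This is at least $M/4$ when
$j\le\sqrt M$. Hence $\pi_e(j\le\sqrt M)\le4/M$.

Given $j_\pm$, the hop times are independent and uniform, so $k_e+j_-$ is
binomial with parameters $j$ and $1/2$. The total variation distance between
this law and its unit shift equals its largest probability, which is at most
$(j+1)^{-1/2}$. Averaging over $j$,
\[
\mathcal N\equiv\sum_k\min[p(k),p(k+1)]\ge1-\zeta,\qquad
\zeta=M^{-1/4}+4/M .
\]
Define two probability densities relative to $\pi_e$:
\begin{equation}\label{r01}
r_e^0=\frac{\min[p(k_e),p(k_e+1)]}{\mathcal N\,p(k_e)},\qquad
r_e^1=\frac{\min[p(k_e-1),p(k_e)]}{\mathcal N\,p(k_e)} .
\end{equation}
Both are at most $1/(1-\zeta)$. The law of $k_e$ under $r_e^1$ is exactly
that of $k_e+1$ under $r_e^0$.

\subsubsection{Transport along a route}

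A {\it route} $\gamma$ is an oriented self-avoiding path or loop of cells
outside $B$. We identify it with its sequence of channels. Starting from
equilibrium, keep the records off $\gamma$ and draw those on $\gamma$
independently from $r_e^a\pi_e$, with $a=0$ or $1$. Relative to the
conditional equilibrium law, the result has density
\[
R^a_\gamma(\xi)=\prod_{e\in\gamma}r^a_e(\xi_e)
\int\pi(d\xi')\,\frac{w(\xi^\gamma)}{w(\xi)},
\]
where $\pi=\prod_e\pi_e$, and $\xi^\gamma$ equals $\xi'$ on $\gamma$ and
$\xi$ elsewhere. The laws of the vector $(k_e)$ under $R^0_\gamma$ and
$R^1_\gamma$ differ exactly by one unit of flux along $\gamma$.

Let $I(\gamma,\gamma')$ count the cells of $\gamma$ within distance one of
$\gamma'$. We claim that
\begin{equation}\label{second}
\Ex[R^a_\gamma R^a_{\gamma'}\mid\cE]\le e^{\delta I(\gamma,\gamma')},
\qquad\delta=14\delta_1-\ln(1-\zeta).
\end{equation}
Write $R^a_{\gamma'}$ using an independent variable $\xi''$. Let
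$\xi^{\cup}$ equal $\xi'$ on $\gamma$, $\xi''$ on $\gamma'\setminus\gamma$,
and $\xi$ elsewhere. In
$\Phi(\xi^\gamma)+\Phi(\xi^{\gamma'})-\Phi(\xi)-\Phi(\xi^\cup)$, a term
cancels unless it depends on channels of both routes. There are at most $7I$
such terms, so
\[
w(\xi^\gamma)\,w(\xi^{\gamma'})/w(\xi)\le e^{14\delta_1I}\,w(\xi^\cup).
\]
The right side does not depend on $\xi_e$ for $e\in\gamma\cup\gamma'$.
Integrating these variables against the factors $r^a_e$ gives one on each
unshared channel. It gives at most $1/(1-\zeta)$ on each shared channel, and
there are at most $I$ of those. The remaining integral of $w(\xi^\cup)$ is
one. This proves Eq.~(\ref{second}).

The number $\kappa=\delta+\sqrt\varepsilon$ is arbitrarily small if first
$M$ and then $\nu$ are large. In the Appendix we construct two kinds of
random routes, from $B$ and from auxiliary variables independent of the
trajectory. Open routes join two given cells on a common lattice line, and
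are defined when both cells are free. Closed routes have positive winding
number along $e_1$, and are defined with probability at least
$1-C\varepsilon$. For two routes drawn independently with the same $B$,
\begin{equation}\label{routes}
\Ex\big[\one(\gamma,\gamma'\text{ defined})\,
(e^{\delta I(\gamma,\gamma')}-1)\big]\le
\begin{cases}C\kappa&\text{for open routes},\\
C\kappa/L&\text{for closed routes}.\end{cases}
\end{equation}

\subsubsection{The one particle density matrix}

Let $P(n,n')=\la n|e^{-\beta H/2}|n'\ra^2/Z$ be the joint law of the
configurations at times $\tau/2$ and $(\tau+\beta)/2$. Writing the Gibbs
state as the product of its two square roots gives, for sites $i\ne i'$,
\begin{equation}\label{overlap}
\la a_{i'}^\dagger a_i\ra=\sum_{n,n'}\sqrt{n_i(n_{i'}+1)}\,
\sqrt{P(n,n')\,P(n-\delta_i+\delta_{i'},n')}\ \ge0 .
\end{equation}
The second time is not inside the window, so $n'$ is determined by $\cE$.

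Take distinct $v,w$ on a common line, and let $G$ be the event that both are
free. On $G$, let $R^a$ be the average of $R^a_\gamma$ over open routes from
$v$ to $w$. Since $\Ex[R^a_\gamma\mid\cE]=1$, Eqs.~(\ref{second}) and
(\ref{routes}) give
\begin{equation}\label{chi}
\Ex[\one_G(R^a-1)^2]\le C\kappa .
\end{equation}
Let $i,i'$ be the droplet sites of $v,w$, and let $p_\cE$ be the conditional
law of $n(\tau/2)$. The law of $n(\tau/2)$ under $R^1$ is its law under
$R^0$ shifted by $\delta_{i'}-\delta_i$. The triangle inequality for total
variation distance, together with $\sqrt{pp'}\ge\min(p,p')$, gives
\[
\sum_n\sqrt{p_\cE(n)\,p_\cE(n-\delta_i+\delta_{i'})}
\ge1-\tfrac12\sum_a\Ex\big[|R^a-1|\bigm|\cE\big].
\]
In Eq.~(\ref{overlap}), write both probabilities as averages over $\cE$ and
keep only environments in $G$ with droplets at $i,i'$. Then use
$\sqrt{\Ex p\;\Ex p'}\ge\Ex\sqrt{pp'}$ and sum over the sites $i,i'$ of the
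two cells. With Eqs.~(\ref{free}) and (\ref{chi}) we find
\begin{equation}\label{line}
\la A_w^\dagger A_v\ra\ge(1-2\eta)\nu\,(1-C\varepsilon-C\sqrt\kappa)
\ge(1-3\eta)\nu .
\end{equation}

To reach general pairs, write $\|O\|^2=\la O^\dagger O\ra$. For $s\ne s'$,
the operator $a_{vs}^\dagger a_{vs'}$ is a partial isometry times
$\sqrt{(n_{vs}+1)n_{vs'}}$. Its mean is therefore at most
$\la h_v+N_v\ra^{1/2}\le C\eta\nu$, and
$|\,\|A_v\|^2-\nu|\le C\eta\nu$. Equation (\ref{line}) now gives
$\|A_v-A_w\|^2\le C\eta\nu$ on every lattice line. Any two cells are joined
by three segments of such lines. By the triangle inequality,
\begin{equation}\label{odlro}
\la A_v^\dagger A_w\ra\ge(1-C\eta)\nu\qquad\text{for all }v,w,
\end{equation}
which proves Eq.~(\ref{R1}).

\subsection{The decomposition of the Gibbs state in amorphous states}
\label{sec:dec}

By Eq.~(\ref{apriori}), the reduced density matrices of all finite regions
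converge in trace norm along subsequences of $L$. So do the averages of
operators bilinear in $a^\dagger,a$. Let $\omega$ be a limit, and $\mu$ its
law of occupations.

For one configuration $n$, put $v$ in $B_0$ unless $v$ and its neighbors
have droplets satisfying the checks at $v$. At time $0$ we have
$B_0\subset B$. Hence $B_0$ obeys Eq.~(\ref{sparse}) under $\mu$. Here and
in Section~\ref{sec:dyn}, clumps and free cells refer to $B_0$. By the sum
in Eq.~(\ref{free}) and the Borel-Cantelli lemma, almost surely all clumps
are finite and each cell lies in finitely many boxes.

We now extract a pattern from $n$. Let $b_v$ be the first bit of $\sigma_v$,
and set $\phi=fb$, $\psi=gb$. By Eq.~(\ref{checks}), $\phi_v\ne0$ requires
$v\in B_0$, and $\psi_v\ne0$ requires $v\in B_0$ or $v+e_1\in B_0$. This
splits $\phi$ and $\psi$ into finitely supported pieces
$\phi^\Gamma,\psi^\Gamma$, one for each clump $\Gamma$.

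The identity $g\phi=f\psi$ at a cell $v$ involves only defects in
$v+\{0,e_1,2e_1,e_2,e_1+e_2,e_3\}$, and these belong to one clump. Hence
$g\phi^\Gamma=f\psi^\Gamma$ for each $\Gamma$. Finitely supported fields are
Laurent polynomials, and $f$ and $g$ are coprime. By unique factorization
there is a finitely supported $b^\Gamma$ with
\[
\phi^\Gamma=fb^\Gamma,\qquad\psi^\Gamma=gb^\Gamma .
\]
The convex hulls of supports add under multiplication of polynomials, and
$f$ has a constant term. So $b^\Gamma$ is supported in the convex hull of
$\Gamma$. The field $b+\sum_\Gamma b^\Gamma$ is thus well defined and solves
Eq.~(\ref{fg}). Call $\hat\alpha(n)$ the corresponding pattern. At a free
cell $v$, the bits at $v,v+e_1,v+2e_1$ are unchanged and form $\sigma_v$.
Therefore
\begin{equation}\label{decode}
\mu(\sigma_v\ne\hat\alpha_v)\le C\varepsilon .
\end{equation}

Changing finitely many occupations or tie-breaking choices changes finitely
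many of the $b_v$ and $b^\Gamma$. The two patterns then differ by a finitely
supported solution of $fb=0$, which must vanish. Thus $\hat\alpha$ is
determined by the occupations outside any finite region. It is also
independent of the tie-breaking, because only finitely many choices enter
each $\hat\alpha_v$. It follows that $\hat\alpha$ is covariant under
translations, and that
$\hat\alpha(\cS_\alpha n)=\hat\alpha(n)+\alpha$. By property (a) of
Section~\ref{sec:patterns}, the law of $\hat\alpha$ is $d\alpha$.

For an operator $O$ on a finite region $\Lambda$, define
\begin{equation}\label{states}
\omega_\alpha(O)=
\frac{\omega\big(O\,\one[\hat\alpha=\alpha\text{ on }\Lambda]\big)}
{\mu(\hat\alpha=\alpha\text{ on }\Lambda)} .
\end{equation}
The indicator is a limit in $L^2(\mu)$ of nonnegative local functions of the
occupations outside $\Lambda$. These commute with $O$, so
Eq.~(\ref{states}) defines a state. Enlarging $\Lambda$ does not change it,
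since two patterns that agree on $\Lambda$ are related by a symmetry that
fixes $O$. We obtain
\begin{equation}\label{decomp}
\omega=\int d\alpha\,\omega_\alpha,\qquad
\omega_\alpha=\omega_0\circ\cS_\alpha ,
\end{equation}
where $\omega_0$, the state of the zero pattern, is translation invariant.

\subsection{Edwards-Anderson parameter and amorphous condensate}
\label{sec:ea}

By Eq.~(\ref{decomp}), $\rho_\alpha(v,s)=r(s+\alpha_v)$ for a single
function $r$ of eight values. Equations (\ref{l1}), (\ref{apriori}) and
(\ref{decode}) give
\begin{equation}\label{profile}
\|r-\nu\delta_0\|_1\le\int d\mu\,\|n_v-\nu\delta_{\hat\alpha_v}\|_1
\le3\eta\nu+C\varepsilon\nu\le4\eta\nu .
\end{equation}
Since $\alpha_v$ is uniform,
\[
q_{\rm EA}=\frac{8\sum_sr(s)^2}{[\sum_sr(s)]^2}-1\ge7-C\eta .
\]
The independence of $\alpha_v$ and $\alpha_w$ gives the second part of
Eq.~(\ref{R2}). By property (b), the same correlations are obtained as
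spatial averages in almost every state. The structure factor of
$\rho_\alpha-\rho$ is therefore a trigonometric polynomial. The frozen
profile is strongly inhomogeneous, yet it has no Bragg peak besides those of
the underlying lattice.

The operators $A_v$ are invariant under $\cS_\alpha$, so Eq.~(\ref{odlro})
holds in every $\omega_\alpha$. In that state,
$\|A_v-a_{v\alpha_v}\|^2\le7\sum_{s\ne0}r(s)\le28\eta\nu$. The
Cauchy-Schwarz inequality yields
\[
\omega_\alpha(a^\dagger_{v\alpha_v}a_{w\alpha_w})\ge(1-C\sqrt\eta)\,\nu ,
\]
which is Eq.~(\ref{R2b}). In any region $\Lambda$, the orbital
$|\Lambda|^{-1/2}\delta_{s,\alpha_v}$ thus holds a fraction at least
$1-C\sqrt\eta$ of the particles. The same particles form the glass and the
condensate.

\section{Real time dynamics and frozen density fluctuations}
\label{sec:dyn}

We now show that the unitary dynamics does not erase the profile. As in
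Mazur's bound~\cite{Mazur}, we compare the density with an almost conserved
quantity. Fix $(v,s)$ and an integer $p$, and define the diagonal operator
\[
Q=\frac1p\sum_{j=1}^p\one[\sigma_{v+2^je_1}+\sigma_{v+2^je_2}=s].
\]
By Eqs.~(\ref{frob}) and (\ref{decode}), in every limit state each indicator
equals $\one[\sigma_v=s]$ with probability at least $1-C\varepsilon$.
Together with Eqs.~(\ref{l1}) and (\ref{apriori}), this gives
\begin{equation}\label{close}
\limsup_{L\to\infty}\|n_{vs}-\nu Q\|\le3\eta\nu+C\sqrt\varepsilon\,\nu
\le4\eta\nu\qquad\text{for every }p .
\end{equation}

No two of the $2p$ cells entering $Q$ are adjacent. A hop therefore changes
$Q$ by at most $1/p$, and only if it occurs on one of $12p$ bonds. The
entries of $e^{-\beta H}$ are nonnegative, so Eq.~(\ref{apriori}) gives
\[
\la[Q,[H,Q]]\ra=\sum_{n\ne n'}\frac{\la n|e^{-\beta H}|n'\ra}Z\,
|H_{nn'}|\,[Q(n)-Q(n')]^2\le\frac{384\,\nu}p .
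\]
In the energy eigenbasis, with Gibbs weights $P_a$ and $E=E_b-E_a$,
\begin{align*}
\la[Q,[H,Q]]\ra&=\sum_{a,b}(P_a+P_b)|Q_{ab}|^2\,E\tanh(\beta E/2),\\
\|Q(t)-Q\|^2&=\tfrac12\sum_{a,b}(P_a+P_b)|Q_{ab}|^2\,|e^{iEt}-1|^2 .
\end{align*}
Now $|e^{iEt}-1|^2\le\min(2|Et|,E^2t^2)\le C(|t|+Tt^2)E\tanh(\beta E/2)$.
Hence
\[
\|Q(t)-Q\|^2\le C(|t|+Tt^2)\,\nu/p .
\]
The norm is invariant under time evolution. Using Eq.~(\ref{close}) twice,
and letting first $L$ and then $p$ go to infinity, we find
\[
\limsup_{L\to\infty}\|n_{vs}(t)-n_{vs}\|\le8\eta\nu
\qquad\text{for every }t.
\]
By symmetry, $\la n_{vs}\ra=\la N_v\ra/8$ and
$\la n_{vs}^2\ra\ge\la n_{v\sigma_v}^2\ra/8\ge(1-3\eta)^2\nu^2/8$. Finally,
\[
{\rm Re}\,\la\delta n(t)\,\delta n\ra
=\la\delta n^2\ra-\tfrac12\|n_{vs}(t)-n_{vs}\|^2 ,
\]
so the left side of Eq.~(\ref{R3}) is at least $7-C\eta$. In the
thermodynamic limit the density correlator never leaves its plateau.

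\section{Superfluid properties}
\label{sec:sf}

Condensation alone does not imply superfluidity, so we turn to the response
to a twist. Multiply the amplitude of hops along $\pm e_1$ by
$e^{\pm i\vartheta}$. The helicity modulus, which measures the non-classical
rotational inertia, is~\cite{FBJ,PC}
\begin{equation}\label{hel}
\Upsilon=\frac1{L^3}\frac{\partial^2F}{\partial\vartheta^2}\Big|_{\vartheta=0}
=\frac{{\rm Var}\,\cJ}{\beta L^3},
\end{equation}
where $\cJ$ is the net number of hops along $e_1$ in the whole trajectory.

Let $\cJ_1$ be the contribution of the interval $[0,\tau/2]$, and set
\[
X=\cJ_1-\Ex[\cJ_1\mid n(0),n(\tau/2)].
\]
The time circle contains at least $\beta/\tau$ intervals of this length with
disjoint interiors. Given the configurations at their ends, the pieces of
the trajectory are independent, and the law of each depends only on its own
ends. Hence
\begin{equation}\label{varsum}
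{\rm Var}\,\cJ\ge(\beta/\tau)\,\Ex X^2 .
\end{equation}

Now use closed routes. One unit of flux around a loop does not change
$n(\tau/2)$. It raises $\cJ_1$ by $L$ times the winding number. For every
closed route, therefore,
\[
\Ex[X(R^1_\gamma-R^0_\gamma)\mid\cE]\ge L .
\]
Let $\mathcal R$ be the average of
$\one(\gamma\text{ defined})(R^1_\gamma-R^0_\gamma)$ over the auxiliary
variables. The route is defined with probability at least $1/2$, so
$\Ex[X\mathcal R]\ge L/2$. Writing
$R^1_\gamma-R^0_\gamma=(R^1_\gamma-1)-(R^0_\gamma-1)$ and using
Eqs.~(\ref{second}) and (\ref{routes}), we get
\[
\Ex\mathcal R^2\le4\,\Ex\big[\one(\gamma,\gamma'\text{ defined})
(e^{\delta I(\gamma,\gamma')}-1)\big]\le C\kappa/L .
\]
The Cauchy-Schwarz inequality gives $\Ex X^2\ge L^3/(C\kappa)$. Inserting
this in Eqs.~(\ref{hel}) and (\ref{varsum}), with $\kappa\le1$,
\begin{equation}
\Upsilon\ge\frac1{C\tau}=\frac\nu{CM}.
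\end{equation}
The argument is the same along the other axes. This proves Eq.~(\ref{R4}).
Choosing $\eta$ with $C\sqrt\eta\le\epsilon_0$ completes the proof of the
statement of Section~\ref{sec:summary}.

\section{Conclusion}
\label{sec:concl}

We have shown that the superglass exists as an equilibrium phase of
identical bosons in three dimensions, with short-range pair repulsion and no
quenched disorder. Compared with the theory of Ref.~\onlinecite{BCZ}, the
decomposition in amorphous states is derived instead of assumed, the phase
extends to positive temperature, no three-body force is needed, the
condensate fraction is close to one, and the stiffness is proved to be
positive.

The result has definite limits. The equivalence of the amorphous states is
protected by the symmetries $\cS_\alpha$, and we make no claim about
perturbations that break them. Periodic patterns exist and are degenerate
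with the others. They have zero weight in our thermodynamic limit, but
special boundary conditions can select them: by Eq.~(\ref{frob}), a torus
whose side is a power of two admits only the zero pattern. We have not shown
that the states $\omega_\alpha$ are pure apart from the phase of the
condensate. In particular, we do not exclude a further weak modulation of
the cell totals $N_v$, although Eq.~(\ref{apriori}) bounds its relative root
mean square amplitude by $\eta$. The filling must be large, and we have not
tried to optimize the constants.

Superfluidity is meant here in the sense of the helicity modulus. The
excitation spectrum, and with it the Landau critical velocity, remains to be
determined. So do the nature of the transitions out of the superglass and
the existence of a comparable model in the continuum.

\appendix
\section{Random routes that avoid the defects}

Here we prove Eq.~(\ref{routes}). We first construct base paths that ignore
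$B$, using the multiscale idea of Refs.~\onlinecite{BPP,HM}. We then deform
them around the defects, as in Ref.~\onlinecite{OAI}.

\subsection{Base paths}

Let $1\le D\le L$. For $\ell=1,2,4,\dots$ and integer $a$, consider the tent
functions $\ell^{3/4}(1-|j-a\ell|/\ell)_+$ whose support lies in $[0,D]$.
Multiply them by independent vectors, uniform in $[-1,1]^2$, and call the
sum $Y(j)$. Then $Y(0)=Y(D)=0$, and $Y$ has Lipschitz constant at most
$2\sum_\ell\ell^{-1/4}\le C$. The base path $\bar\gamma$ joins the
successive cells $v+(j,\lfloor Y(j)\rfloor)$, $0\le j\le D$, by shortest
lattice paths.

For open routes, $w=v+De_1$; the other axes are treated in the same way. For
closed routes, $D=L$, and we add to $Y$ a uniform random translation in
$(\mathbb Z/L\mathbb Z)^2$. For two independent base paths, the Lipschitz
bound gives
\begin{equation}\label{S}
S\equiv\sum_{u\in\bar\gamma}e^{-{\rm dist}(u,\bar\gamma')}
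\le C\sum_{j=0}^DX_j,\qquad X_j=e^{-|Y(j)-Y'(j)|/C},
\end{equation}
with distances taken on the torus.

Let $\mathcal F_j$ contain $Y'$, the translation, and the coefficients of
the tents of $Y$ that do not vanish identically on $[0,j]$. Take $j'>j$ and
set $r=\min(j'-j,D-j')$. If $r\ge2$, let $\ell$ be the largest power of two
with $3\ell/2\le r$. Some tent of this scale is supported in $[j,D]$ and has
height at least $\ell^{3/4}/2$ at $j'$. Its coefficient is independent of
$\mathcal F_j$. Averaging over it spreads $Y(j')$ uniformly over a square of
side at least $\ell^{3/4}$. Thus
$\Ex[X_{j'}\mid\mathcal F_j]\le C(1+r)^{-3/2}$, and
\begin{equation}\label{pred}
\Ex\Big[\sum_{j'>j}X_{j'}\Bigm|\mathcal F_j\Big]\le C_1 ,
\end{equation}
with $C_1$ absolute.

We now use Khas'minskii's argument. For $a>0$,
\begin{equation}\label{tele}
e^{a\sum_{j'>j}X_{j'}}-1
=\sum_{j'>j}(e^{aX_{j'}}-1)\,e^{a\sum_{j''>j'}X_{j''}},
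\end{equation}
and $e^{aX}-1\le(e^a-1)X$ for $0\le X\le1$. If $(e^a-1)C_1\le1/2$, backward
induction with Eq.~(\ref{pred}) shows that
$\Ex[e^{a\sum_{j'>j}X_{j'}}\mid\mathcal F_j]\le2$ for all $j\ge0$. Applying
Eq.~(\ref{tele}) to the full sum then gives
\[
\Ex\,e^{a\sum_jX_j}-1\le2(e^a-1)\sum_j\Ex X_j .
\]
For open paths the last sum is at most $1+C_1$. For closed paths the random
translation gives $\Ex X_j\le C/L^2$. For small $a$ we conclude that
\begin{equation}\label{base}
\Ex\,e^{aS}-1\le Ca\quad\text{(open)},\qquad
\Ex\,e^{aS}-1\le Ca/L\quad\text{(closed)}.
\end{equation}

\subsection{Detours}

Two cells are $*$-adjacent if their distance is one. For a finite
$*$-connected set $\Sigma\subset\mathbb Z^3$, let $\partial\Sigma$ be the
set of cells outside $\Sigma$ that are $*$-adjacent to it and are joined to
infinity by a nearest-neighbor path avoiding it. A theorem of
Kesten~\cite{Kesten,Timar} states that $\partial\Sigma$ is connected by
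nearest-neighbor steps.

Suppose the ends of $\bar\gamma$ are free. For a closed path this has
probability at least $1-C\varepsilon$, by Eq.~(\ref{free}). Lift the path
and $B$ to $\mathbb Z^3$. The $*$-connected components of the lift of $B$
are finite, their boundaries avoid $B$, and both ends of the path lie
outside their bounding boxes.

Follow the path until it first enters such a component $\Sigma$. The
preceding cell is joined to the start outside $\Sigma$, so it lies in
$\partial\Sigma$. The cell after the last visit to $\Sigma$ is joined to the
end outside $\Sigma$, so it also lies in $\partial\Sigma$. Connect these two
cells within $\partial\Sigma$ and continue in the same way. Then project the
resulting walk to the torus. In the open case, erase its loops. In the
closed case, decompose it into self-avoiding loops and keep one with
positive winding number along $e_1$; one exists because the total winding is
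one. With fixed rules for all choices, this defines the route $\gamma$.

Every cell of $\gamma$ lies on $\bar\gamma$, or within distance one of a
clump that meets $\bar\gamma$. Distinct clumps are at distance greater than
three. Hence an encounter of $\gamma$ and $\gamma'$ is either an encounter
of the base paths, or lies within distance two of a clump that is itself
within distance two of both base paths. Denoting by $\sum'$ the sum over
such clumps,
\[
I(\gamma,\gamma')\le e\,S+125\sum\nolimits'_\Gamma|\Gamma| .
\]

Fix the base paths. Write each factor $e^{125\delta|\Gamma|}$ as
$1+(e^{125\delta|\Gamma|}-1)$ and expand the product. Clumps are disjoint,
so Eq.~(\ref{sparse}) gives
\[
\Ex\exp\Big[125\,\delta\sum\nolimits'_\Gamma|\Gamma|\Big]
\le\exp\sum_\Gamma(e^{125\delta}\varepsilon)^{|\Gamma|},
\]
where the last sum runs over all possible clumps within distance two of both
paths. If such a clump has $n$ cells and is within distance two of
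$u\in\bar\gamma$, then ${\rm dist}(u,\bar\gamma')\le3(n-1)+4\le4n$. For
$\delta\le1$ and small $\varepsilon$, the last sum is therefore at most
\[
\sum_{u\in\bar\gamma}\ \sum_{n\ge\max[1,\,{\rm dist}(u,\bar\gamma')/4]}
(C\varepsilon)^n\le C\sqrt\varepsilon\,S .
\]
The left side of Eq.~(\ref{routes}) is thus at most
$\Ex\,e^{C\kappa S}-1$, and Eq.~(\ref{base}) completes the proof.

\end{document}
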